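# Noncrossing partitions without the classification: Hurwitz transitivity, Cohen–Macaulayness and the parking conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $W$ be a well-generated complex reflection group. We reconstruct a point of $V/W$ from a factorization of a Coxeter element by solving a Riemann–Hilbert problem. This gives a direct, case-free proof of Bessis's trivialization theorem. We deduce, again case-free, Hurwitz transitivity, the homotopy Cohen–Macaulay property of the noncrossing partition poset, and the Fuss–Catalan enumeration with its cyclic sieving refinement. We prove the parking conjecture of Armstrong–Reiner–Rhoades and Rhoades in its generic strong form, for every $W$ and every Fuss parameter, and we disprove its strong form. Finally, we prove the shellability conjecture of Mühle and Ripoll for arbitrary generated groups.

## 1. Introduction

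Let $W\subset U(V)$ be a finite irreducible well-generated reflection group of rank $n$, with degrees $2\le d_1\le\dots\le d_n=h$. Put $\zeta=e^{2\pi i/h}$. Fix a *Coxeter element* $c$, that is, an element with a $\zeta$-eigenvector $v$ lying on no reflecting hyperplane.

Let $\ell$ be reflection length, and write $u\le w$ if $\ell(u)+\ell(u^{-1}w)=\ell(w)$. The poset of noncrossing partitions is $NC=[1,c]$. Let $\operatorname{Red}(w)$ be the set of shortest reflection factorizations of $w$. Put $\kappa(w)=\operatorname{codim}V^w$. This function is subadditive, so $\kappa\le\ell$.

Basic invariants give the quotient map $f=(f_1,\dots,f_n):V\to M=\mathbb C^n$. Let $\Delta\in\mathbb C[x_1,\dots,x_n]$ be the discriminant. We use well-generation only through the following property.

> $(*)$ We have $d_i<h$ for $i<n$, and $\Delta$ is monic of degree $n$ in $x_n$.

It follows without case analysis from the duality $d_i+d_i^*=h$ between degrees and codegrees [Be, Theorem 2.4]. This duality is the customary starting point of the theory; Orlik and Solomon observed from the classification that it characterizes well-generated groups. Here *case-free* means that we use only $(*)$ and general invariant theory.

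### Previous results

* **Hurwitz transitivity** on $\operatorname{Red}(c)$ has a uniform proof for real groups [De1]. For complex groups it was checked case by case, partly by computer [Be, Proposition 7.6].
* **Shellability** of $NC$, and hence the Cohen–Macaulay property, is uniform for real groups [ABW] and case by case otherwise [Mü]. Uniform proofs of these first two results are the motivating problem of Mühle and Ripoll [MR, §3].
* **The trivialization theorem** underlies Bessis's proof of the $K(\pi,1)$ conjecture. It was obtained from Hurwitz transitivity by comparing the degree of a map with a separate count of $\operatorname{Red}(c)$; see [Do]. That count is case-free for real groups [CD]. A conceptual geometric proof is called "highly desirable" but "out of reach" in [DLM, §6].
* **Chapoton's formula** [Ch] for multichains has uniform proofs for Weyl groups [GLTW] and real groups [DJ2]. The complex case and the cyclic sieving refinement [BR, KM] were verified case by case.
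* **The parking conjecture** [ARR, Rh1, Rh2] has four forms: strong $\Rightarrow$ generic strong $\Rightarrow$ intermediate $\Rightarrow$ weak. For real groups, the weak form, a character identity, was completed in [DJ1]. The generic strong form was known in types $A,B,C,D,I$ [Rh2]. Stack [St] extended the constructions to complex groups, with case-by-case verifications.

### Results

Put $e=(0,\dots,0,1)\in M$ and
$$\chi_x(z)=\Delta(x+ze)\qquad(x\in M).$$
This is a monic polynomial of degree $n$. We call its roots the *roots of $x$*.

**Theorem A (trivialization).** *Let $s_1,\dots,s_m\in\mathbb C$ be distinct. Monodromy gives a bijection from the points $x\in M$ whose roots all lie in $\{s_1,\dots,s_m\}$ to the factorizations $c=w_1\cdots w_m$ in $W$ with $\sum\kappa(w_j)=n$. The multiplicity of $s_j$ as a root is $\kappa(w_j)$.*

**Theorem B.**
1. *We have $\ell(c)=n$ and $|\operatorname{Red}(c)|=n!\,h^n/|W|$.*
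2. *A factorization $c=w_1\cdots w_m$ has $\sum\kappa(w_j)=n$ if and only if $\sum\ell(w_j)=n$. In particular, $\ell=\kappa$ on $NC$.*
3. *The Hurwitz action is transitive on $\operatorname{Red}(w)$ for every $w\in NC$.*

Fix $k\ge1$ and put $\omega=e^{2\pi i/kh}$. A *noncrossing parking function* is a class $[u;w_0,\dots,w_k]$, where $w_0\cdots w_k=c$, $\sum\ell(w_j)=n$, and $u\in W$ is taken modulo right multiplication by the pointwise stabilizer of $V^{w_0}$. These classes form a set $\operatorname{Park}(k)$. The group $W$ acts by left multiplication on $u$. A generator $g$ of $\mathbb Z_{kh}$ acts by
$$g[u;w_0,\dots,w_k]=[ub^{-1};\,bw_0b^{-1},\,b,\,w_1,\dots,w_{k-1}],\qquad b=cw_kc^{-1}.\tag{1}$$
This is the definition of [Rh1], written in terms of factorizations.

Call a polynomial map $\Theta:V\to V$ *admissible* if it is $W$-equivariant, homogeneous of degree $kh+1$, and $\Theta^{-1}(0)=\{0\}$. Let $V^\Theta$ be the scheme defined by $\Theta(p)=p$. The generator $g$ multiplies linear forms by $\omega$, and so acts on points by $\omega^{-1}$.

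**Theorem C (parking conjecture).** *The admissible maps $\Theta$ with $V^\Theta$ reduced form a nonempty Zariski-open subset of the space of equivariant homogeneous maps of degree $kh+1$. For every such $\Theta$,*
$$V^\Theta\cong\operatorname{Park}(k)\quad\text{as }(W\times\mathbb Z_{kh})\text{-sets}.$$
*For $W=B_3$ and $k=1$, there is an admissible $\Theta$ with $V^\Theta$ not reduced.*

So the generic strong conjecture always holds. The strong conjecture, which asserts the isomorphism for every admissible $\Theta$, is false. The proof also constructs admissible maps without the Cherednik algebras used in [GG].

**Theorem D.** *The poset $NC$ is homotopy Cohen–Macaulay: every open interval $(u,w)$ is homotopy equivalent to a wedge of spheres of dimension $\ell(w)-\ell(u)-2$.*

The last theorem concerns an arbitrary group with a conjugation-closed generating set. The terminology is recalled in §8.

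**Theorem E (Mühle–Ripoll conjecture).** *Suppose that a finite factorization poset has a compatible order. Then each component of its chain graph contains exactly one rising chain. If the poset is chain-connected, then it is totally chain-connected and its natural labeling is an EL-labeling.*

This proves Conjectures 1.3, 5.12 and 5.24 of [MR] and answers their Questions 5.14 and 5.15. Together with Theorem B, it proves [Mü, Conjecture 4.4]. For quasi-Coxeter elements of finite Coxeter groups, the EL statement was recently proved type by type, partly by computer [CPZ]. That paper also records an argument of Thomas for Coxeter elements.

The new statements are Theorems C and E. The conclusions of Theorems A, B and D were essentially known through the classification, and what is new there is the case-free proof. We do not give case-free proofs of the lattice property or of the existence of a compatible order on $NC$, and we use neither. In particular, the uniform result we obtain for $NC$ is Cohen–Macaulayness and not shellability.

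The map $x\mapsto\chi_x$ and its monodromy labels go back to Lyashko, Looijenga and Bessis. Recovering a point from monodromy data is in the spirit of Dubrovin [Du]. The vector fields of §5 are modeled on the powers of the Euler field of a Frobenius manifold [He].

## 2. Standard facts

For $\lambda\in\mathbb C$ put $\lambda\cdot x=(\lambda^{d_1}x_1,\dots,\lambda^{d_n}x_n)$, so that $f(\lambda p)=\lambda\cdot f(p)$. The following facts do not depend on the classification. For the first three, see [LT] and [OT, Chapter 6].

**(F1)** The map $f$ is proper, its fibres are the $W$-orbits, and $|W|=\prod d_i$. Over $\{\Delta\ne0\}$ it is an unramified Galois covering with group $W$.

**(F2)** There are equivariant polynomial maps $\xi_1,\dots,\xi_n:V\to V$ such that the matrix of invariants $(df_i(\xi_j))$, viewed as a matrix of polynomials on $M$, has determinant $\Delta$.

**(F3)** (Springer.) The eigenvalues of $c$ are $\zeta^{1-d_1},\dots,\zeta^{1-d_n}$. In particular $\kappa(c)=n$.

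**(F4)** A weighted homogeneous polynomial map $\mathbb C^n\to\mathbb C^n$, with positive weights and zero fibre $\{0\}$, is finite, proper, open and surjective. Its degree is the product of the target weights divided by the product of the source weights. Every fibre has that many points counted with multiplicity, and the generic fibre is reduced.

Since $f_i(v)=f_i(cv)=\zeta^{d_i}f_i(v)$, we have $f_i(v)=0$ for $i<n$. We scale $v$ so that $f(v)=e$.

## 3. Proof of Theorem A

Let $S\subset\mathbb C$ be finite. We base $\pi_1(\mathbb C\setminus S)$ at a large real number $R$, and identify different choices of $R$ along the real axis. Paths are composed from left to right. Let $\gamma_\infty$ be the counterclockwise circle $|z|=R$.

A *meridian* at $s\in S$ follows a path toward $s$, circles $s$ counterclockwise, and returns along the same path. A *distinguished basis* is a free basis $\gamma_1,\dots,\gamma_m$ of meridians, one for each point of $S$, with product $\gamma_\infty$.

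Call a homomorphism $\rho:\pi_1(\mathbb C\setminus S)\to W$ *minimal* if
$$\rho(\gamma_\infty)=c\qquad\text{and}\qquad\sum_j\kappa(\rho(\gamma_j))=n.$$
This does not depend on the basis. A distinguished basis identifies minimal homomorphisms with the factorizations in Theorem A.

### 3.1. The monodromy of a point

Suppose $S$ contains the roots of $x$. Let $\iota$ be the local inverse of $f$ with $\iota(e)=v$. For large $|z|$ put
$$\varphi_x(z)=z^{1/h}\,\iota\big(z^{-1/h}\cdot(x+ze)\big),$$
where $z^{1/h}>0$ on the positive real axis. Then
$$f(\varphi_x(z))=x+ze,\qquad \varphi_x(z)=z^{1/h}(v+o(1))\quad(z\to\infty).\tag{2}$$
These two properties characterize $\varphi_x$.

By (F1), $\varphi_x$ continues analytically along every path in $\mathbb C\setminus S$. Its continuation along a loop $\gamma$ is $\rho_x(\gamma)\varphi_x$, where $\rho_x$ is a homomorphism to $W$. Continuation along $\gamma_\infty$ replaces $v$ by $\zeta v=cv$ in (2), so $\rho_x(\gamma_\infty)=c$.

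Continuity of path lifting gives *local constancy*: if a fixed loop $\gamma$ avoids the roots of $x$, then $\rho_{x'}(\gamma)=\rho_x(\gamma)$ for all $x'$ near $x$.

**Lemma 3.1.** *The homomorphism $\rho_x$ is minimal. Let $\gamma$ be a meridian at $s$, and put $w=\rho_x(\gamma)$. Then $\kappa(w)$ equals the multiplicity $m_s$ of $s$ as a root of $x$. Along the path defining $\gamma$, the function $\varphi_x$ tends at $s$ to a point $p$, and the stabilizer $W_p$ is the pointwise stabilizer of $V^w$.*

*Proof.* The preimage under $f$ of a small neighborhood of $x+se$ lies in a union of small disjoint balls around the points of one orbit. So the limit $p$ exists, and continuation around $s$ stays in the ball around $p$. Hence $wp=p$.

Put $Z=V^{W_p}$, so that $Z\subseteq V^w$. Equivariance gives $\xi_j(p)\in Z$ for all $j$. The matrix in (F2) therefore has rank at most $\dim Z$ at $x+se$, and its determinant vanishes there to order at least $\operatorname{codim}Z$. Thus
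$$\kappa(w)\le\operatorname{codim}Z\le m_s.$$
Summing over a distinguished basis gives
$$n=\kappa(c)\le\sum_j\kappa(\rho_x(\gamma_j))\le\sum_s m_s=n.$$
So equality holds throughout. In particular $V^w=V^{W_p}$, and the pointwise stabilizer of this space is $W_p$. ∎

### 3.2. The Riemann–Hilbert problem

A *function with monodromy $\rho$* is a holomorphic $V$-valued germ $\varphi$ at $R$ that continues along all paths in $\mathbb C\setminus S$, and whose continuation along each loop $\gamma$ is $\rho(\gamma)\varphi$. Since $W$ is unitary, $\|\varphi\|$ is single-valued.

**Lemma 3.2.** *If $\rho$ is minimal, there is exactly one function $\varphi$ with monodromy $\rho$ that is bounded near $S$ and satisfies $\varphi(z)=z^{1/h}(v+o(1))$ at infinity.*

*Proof.* Functions with monodromy $\rho$ are the holomorphic sections of a flat unitary bundle on $\mathbb C\setminus S$. Extend this bundle to a sheaf $\mathcal E_\rho$ on $\mathbb P^1$ by taking the sections that are bounded near $S\cup\{\infty\}$. This is Deligne's extension [De2], and it has the following local description.

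Let $t$ be a local coordinate at a puncture. Choose an orthonormal eigenbasis $b_j$ of the local monodromy, with eigenvalues $e^{2\pi i\theta_j}$, where $0\le\theta_j<1$. A section on the punctured disc has the form
$$\sum_j a_j(t)\,t^{\theta_j}b_j\tag{3}$$
with single-valued $a_j$. It is bounded exactly when all $a_j$ are holomorphic at $0$.

So $\mathcal E_\rho$ is a vector bundle with local frame $t^{\theta_j}b_j$. In this frame the flat connection has a logarithmic pole with residue $\operatorname{diag}(\theta_j)$. The residue theorem, applied to the determinant bundle, gives
$$\deg\mathcal E_\rho=-\sum_{\text{punctures}}\ \sum_j\theta_j.$$
At infinity take $t=1/z$. The local monodromy is $c^{-1}$, so by (F3) we may take $\theta_j=(d_j-1)/h>0$ and $b_n=v$.

*Vanishing.* Let $\varphi$ be a global section of $\mathcal E_\rho$. Then $\|\varphi\|^2$ is a bounded subharmonic function on $\mathbb C\setminus S$, and it tends to $0$ at infinity. It extends subharmonically across $S$, so it vanishes by the maximum principle. Thus $H^0(\mathcal E_\rho)=0$.

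*Degree.* Riemann–Roch gives $0=h^0(\mathcal E_\rho)\ge\deg\mathcal E_\rho+n$. The same argument applies to the complex conjugate representation $\bar\rho$, for which each nonzero $\theta_j$ is replaced by $1-\theta_j$. By minimality there are exactly $2n$ nonzero exponents: $n$ over $S$ and $n$ at infinity. Therefore
$$\deg\mathcal E_\rho\le-n,\qquad\deg\mathcal E_{\bar\rho}\le-n,\qquad\deg\mathcal E_\rho+\deg\mathcal E_{\bar\rho}=-2n.$$
It follows that $\deg\mathcal E_\rho=-n$.

*Existence.* Enlarge $\mathcal E_\rho$ by replacing the frame vector $t^{1-1/h}v$ at infinity with $t^{-1/h}v$. The new bundle has degree $1-n$, so it has a nonzero section by Riemann–Roch. At infinity this section equals $\lambda z^{1/h}v+o(1)$. We have $\lambda\ne0$ because $H^0(\mathcal E_\rho)=0$. Divide by $\lambda$.

*Uniqueness.* The difference of two solutions is $o(|t|^{-1/h})$ at infinity. Its coefficients in (3) satisfy $a_j=o(|t|^{-d_j/h})$. Since $d_j\le h$, they are holomorphic at $0$. So the difference lies in $H^0(\mathcal E_\rho)=0$. ∎

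### 3.3. The bijection

The function $\varphi_x$ is bounded near $S$, so it is the solution in Lemma 3.2 for $\rho_x$. By (2) it determines $x$. Hence $x\mapsto\rho_x$ is injective.

Conversely, let $\rho$ be minimal, with solution $\varphi$. Each $f_i\circ\varphi$ is single-valued and bounded near $S$, hence entire. At infinity,
$$f_i(\varphi(z))=z^{d_i/h}\big(f_i(v)+o(1)\big).$$
By Liouville's theorem, $f_i\circ\varphi$ is constant for $i<n$, and $f_n(\varphi(z))-z$ is constant. So $f(\varphi(z))=x+ze$ for some $x\in M$, and $\varphi=\varphi_x$ by (2).

The local monodromy of $\varphi$ at a point outside $S$ is trivial. By Lemma 3.1, such a point is not a root of $x$. So the roots of $x$ lie in $S$, and $\rho_x=\rho$. This proves Theorem A. ∎

## 4. Proof of Theorem B

Let $\mathcal P\cong\mathbb C^n$ be the space of monic polynomials of degree $n$. Let $\Lambda:M\to\mathcal P$, $x\mapsto\chi_x$, be the Lyashko–Looijenga map. The roots of $\lambda\cdot x$ are $\lambda^h$ times those of $x$. So $\Lambda$ is weighted homogeneous, with target weights $h,2h,\dots,nh$.

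Theorem A for $S=\{0\}$ gives $\Lambda^{-1}(z^n)=\{0\}$. By (F4), $\Lambda$ is finite of degree $n!\,h^n/|W|$.

**(1)** By Theorem A, the fibre over any squarefree polynomial is in bijection with the factorizations of $c$ into $n$ reflections. Such factorizations therefore exist, and $\ell(c)=n$. A generic fibre gives the count.

All fibres over squarefree polynomials thus have $\deg\Lambda$ points. So **$\Lambda$ is an unramified covering over the squarefree polynomials.**

**(2)** If $\sum\ell(w_j)=n$, then $n=\kappa(c)\le\sum\kappa(w_j)\le n$. Conversely, suppose $\sum\kappa(w_j)=n$. Take the corresponding point $x$ and perturb it to a point with simple roots. The loop $\gamma_j$ now surrounds $\kappa(w_j)$ simple roots. By local constancy and Lemma 3.1, $w_j$ is a product of $\kappa(w_j)$ reflections.

**(3)** Put $r=\ell(w)$. Take two discs $D,D'$ with disjoint closures. Let $x_0$ be the point with roots at their centers that corresponds to the factorization $(w,w^{-1}c)$.

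Let $N\subset\mathcal P$ be the connected open set of polynomials with $r$ roots in $D$ and $n-r$ roots in $D'$. Let $U\subset\Lambda^{-1}(N)$ consist of the points that have the same monodromy as $x_0$ on loops outside the two discs. By local constancy, $U$ is open and closed in $\Lambda^{-1}(N)$.

Since $\Lambda$ is open and proper, each component of $U$ maps onto $N$. By Theorem A, $U$ has only one point over $\Lambda(x_0)$. So $U$ is connected.

It stays connected when we remove the complex hypersurface of points with a multiple root. What remains is a covering of $\operatorname{Conf}_r(D)\times\operatorname{Conf}_{n-r}(D')$ with fibre $\operatorname{Red}(w)\times\operatorname{Red}(w^{-1}c)$. By local constancy, a braid acts on this fibre through its action on a distinguished basis, which is the Hurwitz action. The covering is connected, so this action is transitive. ∎

We also record a criterion for continuity.

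**Lemma 4.1.** *Suppose $\Lambda(x_\nu)\to\Lambda(x)$. Suppose also that $\rho_{x_\nu}(\gamma)=\rho_x(\gamma)$ for large $\nu$, for each $\gamma$ in a set of loops generating the fundamental group of the complement of the roots of $x$. Then $x_\nu\to x$.*

*Proof.* The sequence is bounded because $\Lambda$ is proper. Any limit point has the same roots as $x$ and, by local constancy, the same monodromy. It equals $x$ by Theorem A. ∎

## 5. Vector fields that move the roots

Put $F=\Lambda\circ f:V\to\mathcal P$. For an open set $O\subset\mathbb C$, let $\mathcal P_O$ be the set of polynomials with all roots in $O$.

Let $q$ be holomorphic on $O$. The symmetric vector field $\sum_i q(z_i)\partial_{z_i}$ on $O^n$ descends to a holomorphic vector field $\eta_q$ on $\mathcal P_O$. Its local flow moves each root according to $\dot z=q(z)$. In particular, $\eta_q$ vanishes at a polynomial exactly when $q$ vanishes at all its roots.

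**Lemma 5.1.**

1. *There is a unique holomorphic vector field $X_q$ on $\Lambda^{-1}(\mathcal P_O)$ with $d\Lambda(X_q)=\eta_q$.*
2. *Assume $0\notin O$ or $q(0)=0$. There is a unique holomorphic vector field $Y_q$ on $F^{-1}(\mathcal P_O)$ with $dF(Y_q)=\eta_q$. It is $W$-equivariant and linear in $q$.*
3. *We have $Y_q(p)=0$ if and only if $q$ vanishes at all roots of $F(p)$.*
4. *If all these roots are simple zeros of $q$, then $p$ is a nondegenerate zero of $Y_q$.*

*Proof.* (1) and (2). Let $G$ be $\Lambda$ or $F$. For $G=\Lambda$, let $B\subset\mathcal P$ be the hypersurface of polynomials with a multiple root. For $G=F$, add to $B$ the polynomials vanishing at $0$. By §4 and the identity $\chi_x(0)=\Delta(x)$, the map $G$ is unramified over the complement of $B$. So $\eta_q$ lifts uniquely there.

The flow of $\eta_q$ preserves $B$, so $\eta_q$ is tangent to $B$. Near a point lying over a smooth point of $B$, the finite map $G$ has the standard local form
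$$(a_1,\dots,a_n)\mapsto(b_1,\dots,b_n)=(a_1^m,a_2,\dots,a_n),\qquad B=\{b_1=0\}.$$
The fields tangent to $B$ are generated by $b_1\partial_{b_1},\partial_{b_2},\dots,\partial_{b_n}$. These lift to $\frac1m a_1\partial_{a_1},\partial_{a_2},\dots,\partial_{a_n}$.

The lift of $\eta_q$ is therefore holomorphic outside $G^{-1}(\operatorname{Sing}B)$, which has codimension at least two. It extends by Hartogs' theorem. Equivariance and linearity follow from uniqueness.

(3) If $Y_q(p)=0$, then $\eta_q(F(p))=0$. Conversely, if $\eta_q(F(p))=0$, the integral curve through $p$ stays in a finite fibre of $F$, so it is constant.

(4) Shrink $O$ to a union of small disjoint discs centered at the distinct roots $s$ of $F(p)$. Arrange that $0\notin O$ unless $0$ is one of these roots. Define $q_1(z)=s-z$ on the disc around $s$.

We first treat $q_1$. Its forward real flow contracts each disc to its center. Since $F$ is proper, the flow $\Phi_t$ of $Y_{q_1}$ is defined for all $t\ge0$.

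Let $N$ be a small ball around $p$. The set $\Phi_t(N)$ is connected and contains $p$. For large $t$ it lies in any given neighborhood of the finite set $F^{-1}(F(p))$. Hence $\Phi_t\to p$ uniformly on $N$.

By Cauchy's estimates, $d_p\Phi_t=\exp(t\,d_pY_{q_1})$ tends to $0$. So $d_pY_{q_1}$ is invertible.

Now put $q_\tau=(1-\tau)q+\tau q_1$. Let $\tau$ run along a path from $0$ to $1$ in $\mathbb C$ that avoids the finitely many values where some $q_\tau'(s)$ vanishes. After shrinking the discs, each $q_\tau$ vanishes only at their centers. By (3), in a fixed small ball, $p$ is the only zero of
$$Y_{q_\tau}=(1-\tau)Y_q+\tau Y_{q_1}.$$
The local topological degree at $p$ is therefore independent of $\tau$, and it equals $1$ at $\tau=1$. For an isolated zero of a holomorphic map, this degree equals the multiplicity [GH, §5.2]. So $p$ is a nondegenerate zero of $Y_q$. ∎

## 6. Proof of Theorem C

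### 6.1. A canonical admissible map

View vector fields on $V$ as maps $V\to V$, and set
$$\Theta_0=-h\,Y_{z^{k+1}}.$$
Scaling $V$ by $\lambda$ scales the roots by $\lambda^h$. Uniqueness in Lemma 5.1 therefore gives
$$Y_z(p)=p/h,\qquad\Theta_0(\lambda p)=\lambda^{kh+1}\Theta_0(p).$$
An entire homogeneous map is polynomial. By Lemma 5.1(3), $\Theta_0^{-1}(0)=F^{-1}(z^n)=\{0\}$. So $\Theta_0$ is admissible.

We have $\Theta_0-\mathrm{id}=-h\,Y_{z^{k+1}+z}$. The polynomial $z^{k+1}+z$ has the simple zeros
$$s_0=0,\qquad s_j=e^{-(2j-1)\pi i/k}\quad(1\le j\le k).$$
By Lemma 5.1, the scheme $V^{\Theta_0}$ is reduced, and
$$V^{\Theta_0}=\{p\in V:\text{ all roots of }f(p)\text{ lie in }\{s_0,\dots,s_k\}\}.\tag{4}$$

### 6.2. The equivariant bijection

Let $\gamma_0$ be the meridian at $0$ along the real axis. For $j\ge1$, let $\gamma_j$ be the meridian whose path runs clockwise along $|z|=R$ to $Rs_j$ and then radially to $s_j$. These loops form a distinguished basis, with $\gamma_0\gamma_1\cdots\gamma_k=\gamma_\infty$.

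By Theorems A and B, length-additive factorizations $(w_0,\dots,w_k)$ of $c$ correspond to points $x$ with roots in $\{s_0,\dots,s_k\}$. For such $x$, let $p(x)$ be the limit of $\varphi_x(z)$ as $z\to0$ along the positive real axis. Then $f(p(x))=x$. By Lemma 3.1, the stabilizer of $p(x)$ is the pointwise stabilizer of $V^{w_0}$. By (4), the map
$$\Psi:\operatorname{Park}(k)\to V^{\Theta_0},\qquad[u;w_0,\dots,w_k]\mapsto u\,p(x)$$
is a well-defined $W$-equivariant bijection.

It remains to check the cyclic action. Put $x'=\omega^{-1}\cdot x$ and $\varepsilon=\omega^h=e^{2\pi i/k}$. Let $\alpha$ be the counterclockwise arc of angle $2\pi/k$ from $R$ to $\varepsilon R$. The characterization (2) gives
$$\varphi_{x'}(z)=\omega^{-1}\varphi_x(\varepsilon z),$$
where $\varphi_x$ has been continued along $\alpha$. Hence $\rho_{x'}(\gamma)=\rho_x\big(\alpha\,(\varepsilon\gamma)\,\alpha^{-1}\big)$.

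For $j\ge2$, the loop $\alpha(\varepsilon\gamma_j)\alpha^{-1}$ is homotopic to $\gamma_{j-1}$. For $j=1$, it is the meridian $\beta$ that reaches $s_k=e^{\pi i/k}$ by the counterclockwise arc of angle $\pi/k$. Thus $\beta=\gamma_\infty\gamma_k\gamma_\infty^{-1}$, and $\rho_x(\beta)=cw_kc^{-1}=b$.

Finally, consider $\alpha$ followed by the radius from $\varepsilon R$ toward $0$. If its endpoint is allowed to move near $0$, this path is homotopic to $\beta$ followed by the real radius. So $x'$ corresponds to the factorization $(bw_0b^{-1},b,w_1,\dots,w_{k-1})$, and
$$p(x')=\omega^{-1}b\,p(x).$$
Comparing with (1), we get
$$\Psi\big(g[u;w_0,\dots,w_k]\big)=ub^{-1}p(x')=\omega^{-1}\,\Psi[u;w_0,\dots,w_k].$$

### 6.3. Other admissible maps

We use Rhoades's deformation argument [Rh2]. The admissible maps form a Zariski-open subset $\mathcal H$ of a vector space. The family $\{(\Theta,p):\Theta(p)=p\}$ is proper over $\mathcal H$, because the homogenized equations $\Theta(p)=t^{kh}p$ have no nonzero solution with $t=0$.

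The set $\mathcal U\subset\mathcal H$ where all fixed points are nondegenerate is therefore Zariski-open. It contains $\Theta_0$, so it is nonempty and connected. Over $\mathcal U$ the family is a finite covering with a fibrewise action of $W\times\mathbb Z_{kh}$. All its fibres are therefore isomorphic to $V^{\Theta_0}\cong\operatorname{Park}(k)$.

For real $W$, complex conjugation shows that the result also holds when $g$ acts on points by $\omega$, as in [Rh2].

### 6.4. The strong conjecture fails

Let $W=B_3$ act on $\mathbb C^3$ by signed permutations, so that $h=6$. Put $y_i=p_i^2$, and let $E_1,E_2,E_3$ be the elementary symmetric functions of $y_1,y_2,y_3$. Define
$$\Theta(p)_i=p_i\,Q(y_i),\qquad Q(T)=E_1T^2+(E_2-E_1^2)T+E_3+E_1^3.$$
This map is equivariant and homogeneous of degree $7$.

Suppose $\Theta(p)=0$ with $p\neq0$. Then $Q$ is not the zero polynomial, and every nonzero $y_i$ is a root of it. So the $y_i$ take at most two distinct nonzero values. Up to scaling and permutation, the cases are as follows.

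* For $y=(1,0,0)$, $(1,1,0)$, $(1,1,1)$, the value $Q(1)$ is $1$, $7$, $25$ respectively.
* For $y=(1,s,0)$, $(1,1,s)$ with $s\ne0,1$, the quotient $(Q(s)-Q(1))/(s-1)$ is $s$, $s-1$ respectively.

Each case is a contradiction, so $\Theta$ is admissible.

However, $\Theta(1,t,0)=(1,t,0)+O(t^2)$. So $(1,0,0)$ is a degenerate fixed point. By Bézout's theorem, $V^\Theta$ has fewer than $7^3=|\operatorname{Park}(1)|$ points. This completes the proof of Theorem C. ∎

### 6.5. Enumeration

Partial products identify the $W$-orbits on $\operatorname{Park}(k)$ with the multichains $\pi_1\le\dots\le\pi_k$ in $NC$. So $g$ acts on these multichains. Put
$$\operatorname{Cat}^{(k)}(q)=\prod_{i=1}^n\frac{1-q^{kh+d_i}}{1-q^{d_i}}.$$

**Corollary 6.1.**

1. *The element $(w,g^d)$ fixes exactly $(kh+1)^{\dim\ker(w-\omega^d)}$ parking functions.*
2. *The element $g^d$ fixes exactly $\operatorname{Cat}^{(k)}(\omega^d)$ multichains. In particular, there are $\prod_i(kh+d_i)/d_i$ multichains.*
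3. *Let $Z$ be a flat of the reflection arrangement, with setwise stabilizer $N_Z$ and pointwise stabilizer $W_Z$. Let $P_Z$ be the characteristic polynomial of the arrangement restricted to $Z$. The number of multichains with $V^{\pi_1}$ in the orbit of $Z$ is $P_Z(kh+1)/[N_Z:W_Z]$.*

*Proof.* Suppose $\Theta_0$ preserves a subspace $E$. The fixed points of its restriction are nondegenerate, and none lies at infinity. By Bézout's theorem there are $(kh+1)^{\dim E}$ of them.

The subspace $E=\ker(w-\omega^d)$ is preserved, because $\Theta_0$ commutes with $\omega^{-d}w$. This proves (1).

By Burnside's lemma, the number of $W$-orbits fixed by $g^d$ is the average over $w$ of the numbers in (1). Solomon's formula [So] gives
$$\frac1{|W|}\sum_{w\in W}\frac{\det(1-q^{kh+1}w^{-1})}{\det(1-qw^{-1})}=\operatorname{Cat}^{(k)}(q).$$
As $q\to\omega^d$, each eigenvalue of $w$ equal to $\omega^d$ contributes a factor $kh+1$. Every other eigenvalue contributes $1$. This proves (2).

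Every flat is preserved by $\Theta_0$. By Möbius inversion, exactly $P_Z(kh+1)$ fixed points lie in $Z$ and in no smaller flat. By Steinberg's theorem these have stabilizer $W_Z$, so $N_Z/W_Z$ acts freely on them. Its orbits correspond to the multichains in (3). ∎

## 7. Proof of Theorem D

Every interval of $NC$ is isomorphic to $[1,w]$ for some $w\in NC$. Let $r=\ell(w)$, and let $K$ be the order complex of the open interval $(1,w)$. It has dimension $r-2$. The cases $r\le2$ are immediate. For $r\ge3$ we must show that $K$ is $(r-3)$-connected.

We will show that $K$ is homotopy equivalent to the complement of a subset of real codimension at least $r-1$ in a contractible manifold.

**Step 1: a smooth slice.** Write $c=w\,t_1\cdots t_{n-r}$ with reflections $t_j$, and put $s_j=-1-j$. Let $x_0$ be the point corresponding to this factorization, with roots $0,s_1,\dots,s_{n-r}$. Here the meridian at $0$ is taken along the positive real axis, and the others through the lower half-plane.

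Let $D$ be the open unit disc, and let $D_j$ be the open disc of radius $1/4$ around $s_j$. Let $\Omega\subset M$ be the open set of points that have $r$ roots in $D$, one root in each $D_j$, and the same monodromy as $x_0$ on loops outside these discs.

On $\Omega$, let $\sigma_0$ be the sum of the roots in $D$, and let $\sigma_j$ be the root in $D_j$. These functions are holomorphic. Put
$$\Sigma=\{x\in\Omega:\ \sigma_0=0,\ \sigma_j=s_j\text{ for }1\le j\le n-r\}.$$
Apply Lemma 5.1(1) to the indicator functions of the discs. The derivatives of the $\sigma_j$ along the resulting vector fields form the matrix $\operatorname{diag}(r,1,\dots,1)$. So the $d\sigma_j$ are everywhere independent, and $\Sigma$ is a complex manifold of dimension $r-1$.

**Step 2: the real locus.** For $x\in\Sigma$, let $b_1>\dots>b_m$ be the distinct real parts of its roots in $D$. For $b\in(-1,1)$ different from all $b_j$, let $\delta_b$ be the loop that goes from $R$ to $1$ along the real axis, runs counterclockwise around the boundary of $D\cap\{\operatorname{Re}z>b\}$, and returns.

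These loops are initial products of a suitable distinguished basis. By Theorems A and B, as $b$ decreases, $\rho_x(\delta_b)$ runs through a chain
$$1=\pi_0<\pi_1<\dots<\pi_m=w.$$
The difference $\ell(\pi_j)-\ell(\pi_{j-1})$ is the number of roots with real part $b_j$, counted with multiplicity. Therefore
$$1>b_1>\dots>b_m>-1,\qquad\sum_j\big(\ell(\pi_j)-\ell(\pi_{j-1})\big)b_j=0.\tag{5}$$
Call the chain together with the numbers $b_j$ the *data* of $x$.

Let $\Sigma_{\mathrm{re}}\subset\Sigma$ be the set of points with only real roots. By Theorems A and B, each chain from $1$ to $w$, with numbers satisfying (5), is the data of exactly one point of $\Sigma_{\mathrm{re}}$. The case $m=1$ gives $x_0$. Hence
$$x\longmapsto\left(\sum_{j=1}^{m-1}\frac{b_j-b_{j+1}}{b_1-b_m}\,\pi_j,\ \ \max_j|b_j|\right)$$
is a bijection from $\Sigma_{\mathrm{re}}\setminus\{x_0\}$ to $K\times(0,1)$.

By Lemma 4.1, its inverse is continuous on each closed simplex times $(0,1)$, and tends uniformly to $x_0$ as the last coordinate tends to $0$. Since $K$ is compact and $\max_j|b_j|$ is continuous, $\Sigma_{\mathrm{re}}$ is homeomorphic to the open cone on $K$, with apex $x_0$.

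**Step 3: flattening the roots.** For $0<\tau\le1$, define $T_\tau(a+ib)=a+i\tau b$ on $\overline D$. Extend this to an isotopy of $\mathbb C$ supported in $|z|\le3/2$, with $T_1=\mathrm{id}$. Transport the roots and the monodromy of $x\in\Sigma$ by $T_\tau$. By Theorem A this defines a point $H_\tau(x)\in\Sigma$. By Lemma 4.1, it depends continuously on $(x,\tau)$.

Let $H_0(x)$ be the point of $\Sigma_{\mathrm{re}}$ with the same data as $x$. No root crosses a loop $\delta_b$ during the deformation, so
$$\rho_{H_\tau(x)}(\delta_b)=\rho_x(\delta_b)\qquad(0\le\tau\le1).$$
This value is locally constant in $x$. The loops $\delta_b$ and the loops outside the discs generate the fundamental group of the complement of the roots of $H_0(x)$. So Lemma 4.1 gives continuity at $\tau=0$ as well.

Thus $H$ is a deformation retraction of $\Sigma$ onto the cone $\Sigma_{\mathrm{re}}$. In particular, $\Sigma$ is contractible.

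**Step 4: general position.** Let $\Sigma_{\mathrm{im}}=H_0^{-1}(x_0)$. This is the set of points of $\Sigma$ whose roots in $D$ are all purely imaginary. The homotopy $H$ retracts $\Sigma\setminus\Sigma_{\mathrm{im}}$ onto $\Sigma_{\mathrm{re}}\setminus\{x_0\}$. So
$$\Sigma\setminus\Sigma_{\mathrm{im}}\simeq K.$$
The set $\Sigma_{\mathrm{im}}$ is closed in $\Sigma$ and semialgebraic. Since $\Lambda$ is finite, its real dimension is at most $r-1$. It is therefore a finite union of submanifolds of real codimension at least $r-1$ in $\Sigma$.

A sphere of dimension $j\le r-3$ in $\Sigma\setminus\Sigma_{\mathrm{im}}$ bounds a disc in $\Sigma$. This disc has dimension less than $r-1$, so by transversality it can be moved off $\Sigma_{\mathrm{im}}$ with its boundary fixed. Hence $K$ is $(r-3)$-connected. ∎

## 8. Proof of Theorem E

This section is independent of the previous ones. Let $G$ be a group generated as a monoid by a conjugation-closed set $A$. Define $\ell$, $\le$ and $\operatorname{Red}$ using $A$ in place of the reflections. Fix $c\in G$ with $\operatorname{Red}(c)$ finite, and put $A_g=\{a\in A:\ell(a)=1,\ a\le g\}$.

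We use the following notions and elementary facts from [MR, §§2 and 5].

* The product of any subword of a reduced factorization of $g$ lies below $g$. Each interval $[u,w]$ is isomorphic to $[1,u^{-1}w]$.
* The *natural labeling* gives a cover $u\lessdot w$ the label $u^{-1}w$. It identifies the maximal chains of $[1,g]$ with $\operatorname{Red}(g)$.
* Two factorizations are adjacent in the *chain graph* if they differ only in two consecutive positions. The poset is *chain-connected* if this graph is connected, and *totally chain-connected* if this holds for every interval.
* Given a linear order $\prec$ on $A_c$, a factorization is *rising* if it is weakly increasing. The order is *compatible* if every $g\le c$ of length two has exactly one rising reduced factorization.
* The natural labeling is an *EL-labeling* if every $g\le c$ has exactly one rising reduced factorization, and this factorization is lexicographically first.

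Assume that $\prec$ is compatible.

**Step 1: length two.** Let $g\le c$ have length two. The map $a\mapsto a^{-1}g$ permutes $A_g$. Exactly one element $a$ satisfies $a\preceq a^{-1}g$, and it must be the minimum. Every other element maps to a smaller one, hence by induction to its predecessor. So:

> (†) The element $a^{-1}g$ is the next element of $A_g$ after $a$, going cyclically downward.

Conversely, (†) implies compatibility. So every cyclic shift of $\prec$ is compatible, as in [MR, Lemma 5.9].

**Step 2: length three.** Let $g\le c$ have length three. We show that each component of its chain graph contains at most one rising factorization.

Arrange the $N$ elements of $A_g$ on a circle in the order $\prec$. Let $d(a,b)\in\{1,\dots,N\}$ be the number of downward steps from $a$ to $b$, with $d(a,a)=N$.

Form the directed graph $\Gamma$ on $A_g$ with an edge $a\to b$ of weight $d(a,b)$ whenever $b\in A_{a^{-1}g}$. This condition says that $ab\le g$ and $\ell(ab)=2$. By (†) applied to $ab$, every edge lies on a closed walk of weight $N$.

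For each $a$, let $a\to\nu(a)$ be the outgoing edge of least weight. Call these edges *short*.

*Claim.* Every edge $a\to b$ can be replaced by a walk of short edges from $a$ to $b$ with the same total weight.

We argue by induction on the weight. Suppose $b\ne\nu(a)$. Choose $b'\in A_{a^{-1}g}$ with $d(a,b')$ as large as possible subject to $d(a,b')<d(a,b)$. Then $b$ is the next element of $A_{a^{-1}g}$ after $b'$, going downward. By (†) applied to $a^{-1}g$, there is an edge $b'\to b$. Moreover,
$$d(a,b)=d(a,b')+d(b',b).$$
The induction hypothesis applies to both $a\to b'$ and $b'\to b$. This proves the claim.

It follows that every vertex lies on a closed walk of short edges of total weight $N$. So $\nu$ is a permutation, and each of its cycles goes around the circle exactly once. Each cycle therefore contains exactly one element $a$ with $a\preceq\nu(a)$. By the claim, the cycles of $\nu$ are exactly the components of $\Gamma$.

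Let $(a,b,b')\in\operatorname{Red}(g)$ be rising. By Step 1, $b=\min A_{a^{-1}g}$, so $a\preceq b\preceq\nu(a)$. Thus $a$ is determined by its component in $\Gamma$, and $a$ determines $b$ and $b'$.

The three letters of any factorization lie in one component of $\Gamma$, and adjacent factorizations share a letter. So each component of the chain graph contains at most one rising factorization.

**Step 3: arbitrary length.** Let $g\le c$. Rewrite an element of $\operatorname{Red}(g)$ by replacing a consecutive pair $a_i\succ a_{i+1}$ with the rising factorization of $a_ia_{i+1}$.

Each rewriting lowers the factorization lexicographically, so the process terminates. The irreducible factorizations are the rising ones. The equivalence classes generated by rewriting are the components of the chain graph.

Two rewritings at disjoint pairs commute. Two rewritings at overlapping pairs take place inside a factor of length three. Their results lie in the same component of the chain graph of that factor, so by Step 2 they reduce to the same rising factorization of it.

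The system is thus terminating and locally confluent. By Newman's lemma [Ne], each equivalence class has a unique irreducible element. This proves the first assertion of Theorem E, for every $g\le c$.

**Step 4: passing to intervals.** Suppose $[1,c]$ is chain-connected, and let $a\in A_c$. Shift the order cyclically so that $a$ is least. By Steps 1 and 3, $c$ has exactly one rising factorization for the shifted order.

Putting $a$ in front of a rising factorization of $a^{-1}c$ gives a rising factorization of $c$. So $a^{-1}c$ has only one rising factorization, and $[1,a^{-1}c]$ is chain-connected by Step 3.

Every $g\le c$ is a suffix of a reduced factorization of $c$, so it is reached by repeatedly deleting a first letter. Hence every $[1,g]$ is chain-connected.

Return to the original order. By Step 3, every $g\le c$ has exactly one rising factorization. The lexicographically first factorization is irreducible, so it is the rising one. The natural labeling is therefore an EL-labeling. ∎

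**Remark.** Conjecture 6.7 of [MR] also follows. Let $b\prec a$ be consecutive in $A_g$, and shift the order so that $a$ is least and $b$ is greatest in $A_g$. Some rising factorization of $g$ starts with $a$, and some rising factorization ends with $b$. By uniqueness they coincide, so $ab\le g$. The reduced cycle graph of [MR] therefore has an edge between each consecutive pair, and induces a linear order.
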